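\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}

\newcommand{\cO}{{\cal O}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cI}{{\cal I}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\vf}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\mn}{{\mathfrak n}}
\newcommand{\mm}{{\mathfrak m}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{defi}{Definition}
\newtheorem{pred}{Proposition}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}

\title{A symplectic form which comes from $K_2$ has a canonical
quantization in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The quantization theory of Bezrukavnikov and Kaledin in characteristic $p$
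requires the symplectic form to be killed by the Cartier operator. They asked
for a parallel theory for forms fixed by this operator, and for a theory in
mixed characteristic. In this paper we construct one for $p>2$. We prove that
a smooth affine or proper variety whose symplectic form comes from a section
of $W\Om^2_{\log}$ has a canonical lift to the Witt vectors $W$, and that this
lift has a canonical quantization over $W[[q-1]]$. At every $p$-power root of
unity the center of the quantization is the structure sheaf of the lift.
We classify the quantizations which are locally modelled on quantum tori in
this way by a $p$-adic version of $K_2$.
\end{abstract}

\section{Introduction}
In characteristic zero every smooth affine symplectic variety admits a
deformation quantization \cite{K1}. In characteristic $p$ the general
existence theorem is due to R. Bezrukavnikov and D. Kaledin \cite{BK}.
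It produces Frobenius-constant quantizations, in which the $p$-th powers of
functions lift to the center. This theory was developed further in \cite{BKTV},
\cite{BV}. By theorem 1.11 of \cite{BK} it can apply only if the Cartier
operator $C$ kills the symplectic form $\om$.

On a torus, an ordinary abelian variety, or an ordinary K3 surface the natural
condition is $C(\om)=\om$. In remark 1.14 of \cite{BK} Bezrukavnikov and
Kaledin ask for a parallel theory for such forms, and ask what should replace
their second cohomological condition $C^1([\om])=0$. In their introduction
they also leave open the case of mixed characteristic.

In this article we give such a theory. The second condition is replaced by the
requirement that $\om$ lift to a global section of
$W\Om^2_{\log}$, that is, to a compatible system of sections of the sheaves
$K_2/p^m$. From such a section on an affine or proper variety we construct a
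lift to $W$ and a quantization over $W[[q-1]]$, both unique up to isomorphism.

Our strategy loosely resembles the proof of the formality theorem given by
V. Dolgushev, D. Tamarkin, and B. Tsygan \cite{DTT}. They use the fact that
polyvector fields are generated in degrees $0$ and $1$. On the generating
part, counting degrees leaves no freedom for the higher operations. One small
object built from the generators then maps to both algebras under comparison,
and the result globalizes without Gelfand-Fuchs descent. The operadic tools of
\cite{DTT} need characteristic zero, but our argument, which is multiplicative,
does not. Logarithmic forms are generated in degree $1$ by units, and a
system of units which serve as coordinates has an exact quantum counterpart,
namely a system of $q$-shift operators. We compare two expressions of $\om$
through such generators by means of a $q$-difference module of rank one, on
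which both quantum tori act. Counting weights shows that the comparison is
unique up to inner automorphisms. The local algebras can then be glued directly,
without the formal geometry used in \cite{BK}.

The expectation that $K_2$ governs $q$-quantization appears in the work of
V. Fock and A. Goncharov \cite{FG}, M. Kontsevich \cite{K2}, and S. Gukov and
P. Su{\l}kowski \cite{GS}. The closest earlier construction is that of
\cite{FG}, where the quantization and its quantum Frobenius map are obtained
from a cluster atlas. We assume no atlas. The formula for our $q$-difference
module is modelled on the admissible series of M. Kontsevich and Y. Soibelman
\cite{KS}, and a related use of Frobenius lifts at roots of unity is found in
\cite{GSWZ}. We also use the formula for K. Kato's syntomic symbol map
\cite{Kato} and the integral logarithm of R. Oliver and M. Taylor
\cite{Oliver}. The properties of these two maps which we need are proved below.

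The rest of the introduction fixes notation and collects facts about symbols.
In section 2 we prove a Darboux theorem and compare the quantum tori of
different charts. Section 3 contains the main result, theorem \ref{main}.
In section 4 we apply it to affine and proper varieties. The last section
lists questions which remain open.

\subsection{Notation}
The field $k$ is perfect of characteristic $p>2$, and $W=W(k)$. By $X_0$ we
denote a smooth separated $k$-scheme of finite type. A {\it lift} of $X_0$ is
a smooth $p$-adic formal $W$-scheme $X$ with special fiber $X_0$. We write
$\cO$ and $\Om^i$ for its sheaves of functions and of continuous forms over
$W$. Sheaves live on the \'etale site of $X_0$, and ``locally'' refers to this
site.

The letter $A$ stands for the ring of functions on an affine formal scheme of
this kind, and $A_0=A/p$. For a Frobenius lift $\vf:A\to A$ we denote by
$\vf_i$ the operator $p^{-i}\vf^*$ on $i$-forms. Modulo $p$ we have
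$C\vf_i={\rm id}$. The Poisson bracket of $\dlog x\wedge\dlog y$ is normalized
by $\{y,x\}=xy$.

We put $h=q-1$, $[e]=1+q+\dots+q^{e-1}$, and
$$
\La_m=W[q]/(q^{p^m}-1)\,,\qquad \La=\varprojlim\La_m=W[[h]]\,.
$$
By $\Phi_r$ we denote the $p^r$-th cyclotomic polynomial, so that $\Phi_0=h$.
For $i\ge1$ multiplication by $h^i$ identifies $W[q]/([p^m])$ with $h^i\La_m$.
Hence
\begin{equation}\label{gr}
h^i\La_m/h^{i+1}\La_m\cong W/p^m\,,\qquad i\ge 1\,.
\end{equation}

\subsection{Preliminaries}

\subsubsection{Toric coordinates}
Units $z_1,\dots,z_d\in A$ are {\it toric coordinates} if the forms
$\dlog z_j$ are a basis of $\Om^1_A$. Such coordinates exist locally. We denote
the dual vector fields by $\theta_j$. Since $A$ is formally \'etale over
$\bbZ_p[z^{\pm1}]$, it has the following property.
\begin{itemize}
\item[(E)] Let $S$ be a commutative ring, complete with respect to an ideal
$\mn\ni p$. A homomorphism $A\to S/\mn$ has a unique lift $A\to S$ which sends
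the $z_j$ to prescribed lifts of their images.
\end{itemize}
In particular, there is a unique Frobenius lift $\vf_z$ with
$\vf_z(z_j)=z_j^p$. For every $m$ we have
\begin{equation}\label{weights}
A=\bigoplus_{a\in(\bbZ/p^m)^d}A(a)\,,\qquad A(a)=z^a\,\vf_z^m(A)\,.
\end{equation}
We call $a$ the {\it weight}, write $F_a$ for the components of $F\in A$, and
denote by $v(a)$ the largest $v\le m$ such that $p^v$ divides $a$. On $A(a)$
we have $\theta_j\equiv a_j$ modulo $p^m$.

Let $B_j\subset\Om^1_{X_0}$ be the sheaf of reductions of the forms $p^{1-j}dF$,
where $dF$ is divisible by $p^{j-1}$. Decomposition (\ref{weights}) with $m=j$
shows that $B_j$ is the reduction of $\sum_{i<j}\vf_1^i(d\cO)$. Thus $B_j$ is
the usual sheaf of forms killed by $C^j$. It does not depend on the lift,
$B_0=0$, $B_1\cong\cO_{X_0}/\cO_{X_0}^p$, and there are exact sequences
\begin{equation}\label{Bj}
0\to B_1\to B_j\stackrel{C}{\longrightarrow}B_{j-1}\to0\,.
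\end{equation}
We denote by $\cH_m$ the image of $d:\cO\to\Om^1/p^m$. The powers of $p$ filter
it with quotients $B_1,\dots,B_m$. Since $B_1$ is coherent over $\cO_{X_0}^p$,
the sheaves $B_j$ and $\cH_m$ have no higher cohomology on affine schemes.

\subsubsection{Symbols}
For a Frobenius lift $\vf$ and a unit $u$ we put
$$
\ell(u)=\frac1p\log\frac{u^p}{\vf(u)}\,,\qquad\mbox{so that}\qquad
\vf_1\dlog u=\dlog u-d\ell(u)\,.
$$
To an element $\xi=\sum u_i\otimes v_i$ of $A^\times\otimes A^\times$ we attach
the forms
\begin{equation}\label{reg}
\begin{aligned}
\om(\xi)&=\sum\dlog u_i\wedge\dlog v_i\,,\\
\beta(\xi)&=\sum\big(\ell(u_i)\dlog v_i-\ell(v_i)\,\vf_1\dlog u_i\big)\,.
\end{aligned}
\end{equation}
They satisfy $d\beta(\xi)=\om(\xi)-\vf_2\,\om(\xi)$. We say that $\xi$ is
{\it null modulo} $p^m$ if
$$
\om(\xi)\in p^m\Om^2_A\,,\qquad \beta(\xi)\in dA+p^m\Om^1_A\,.
$$

\begin{pred}\label{indep}
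Let $f:A'\to A$ be a homomorphism of $W$-algebras, where $A'$ has \'etale
coordinates $t_i$. If $\xi$ is null modulo $p^m$ for some Frobenius lift $\vf'$
of $A'$, then $f(\xi)$ is null modulo $p^m$ for every Frobenius lift $\vf$
of $A$.
\end{pred}
{\bf Proof.} Write $\vf f(t_i)=f\vf'(t_i)+p\delta_i$. Taylor's formula gives
a homomorphism $\phi_s:A'\to A[[ps]]$ with
$\phi_s(t_i)=f\vf'(t_i)+ps\delta_i$. It joins $f\vf'$ to $\vf f$. For units
$u,v$ of $A'$ set
$$
a=\frac1p\log\frac{f(u)^p}{\phi_s(u)}\,,\qquad
b=\frac1p\log\frac{f(v)^p}{\phi_s(v)}\,,
$$
$$
\beta_s=a\dlog f(v)-b\,(\dlog f(u)-da)\,.
$$
Denoting the derivative in $s$ by a dot, we have
$p^{-1}\phi_s^*\dlog u=\dlog f(u)-da-\dot a\,ds$. It follows that
\begin{equation}\label{homot}
\dot\beta_s=-p^{-2}\,i_{\partial_s}\phi_s^*\,\om(u\otimes v)+d(\dot a\,b)\,.
\end{equation}
We sum over the terms of $\xi$ and integrate from $0$ to $1$.

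Since $\dot a,\dot b\in A[[ps]]$, the integral of $\dot a b$ is a series of
elements of $A$ with the coefficients $p^{i+j}/((j+1)(i+j+2))$. These
coefficients tend to zero. They are $p$-integral because
${\rm ord}_p(N)\le(N-1)/2$. For a form $g\,dt_i\wedge dt_j$ the first term of
(\ref{homot}) leads to the coefficients $p^N/(N+1)$ and $p^N/(N+2)$, which are
integral as well. As $\om(\xi)$ is divisible by $p^m$, we get
$\beta(f(\xi))-f^*\beta(\xi)\in dA+p^m\Om^1_A$. $\Box$

Thus local nullity does not depend on $\vf$. We denote by $\cK_m$ the quotient
of the sheaf $\cO^\times\otimes\cO^\times$ by the sections which are locally
null modulo $p^m$.

\begin{defi}
A $K_2$-structure on $X$ is a compatible system $\xi=(\xi_m)$ of global
sections of the sheaves $\cK_m$. It is symplectic if the closed form
$\om(\xi)=\lim\om(\xi_m)$ is nondegenerate.
\end{defi}

\begin{pred}\label{symbols}
The elements $u\otimes v+v\otimes u$ and $u\otimes(1-u)$ vanish in $\cK_m$.
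There is a homomorphism $\varepsilon:\Om^1\to\cK_m$ such that
$\varepsilon(a\dlog v)=\exp(pa)\otimes v$, and
\begin{equation}\label{eps}
\om(\varepsilon(\eta))=p\,d\eta\,,\qquad
\beta(\varepsilon(\eta))\equiv p\,\eta-\vf_1\eta\mod d\cO\,.
\end{equation}
\end{pred}
{\bf Proof.} For the first element $\om=0$ and $\beta=d(\ell(u)\ell(v))$.

For the second, proposition \ref{indep} allows us to assume that $A$ is the
completion of $W[u^{\pm1},(1-u)^{-1}]$ and that $\vf(u)=u^p$. Then $\om=0$ and
$\beta=-\ell(1-u)\dlog u$. The function $\ell(1-u)$ is regular at $u=0$, with
the expansion $-\sum_{p\nmid N}u^N/N$. Hence it has no component of weight
divisible by $p$. On the other components $u\partial_u$ is invertible, so
$\beta$ is exact.

Finally, $\ell(\exp(pa))=pa-\vf(a)$ and $\vf_1\dlog\exp(pa)=d\vf(a)$. This gives
(\ref{eps}) for $\eta=a\dlog v$. In turn, (\ref{eps}) shows that the class of
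$\sum\exp(pa_i)\otimes v_i$ depends only on the form $\sum a_i\dlog v_i$. $\Box$

For $r\ge1$ we put $\cK_m^r=\cK_m/\varepsilon(p^{r-1}\Om^1)$. This is a quotient
of $(\cO/p^r)^\times\otimes(\cO/p^r)^\times$. It depends only on the reduction
of $X$ modulo $p^r$, since formal lifts of a smooth $W/p^r$-scheme exist locally
and are locally isomorphic. For $r>m$ we have $\cK^r_m=\cK_m$.

Let $K_2$ be the Milnor $K$-sheaf of $X_0$. By the theorem of Bloch, Kato, and
Gabber, the symbol map
\begin{equation}\label{BKG}
K_2/p^m\longrightarrow W_m\Om^2_{X_0,\log}
\end{equation}
is an isomorphism of \'etale sheaves \cite{BlK}, \cite{Morrow}. For $m=1$ its
target is the sheaf of closed $2$-forms fixed by $C$ \cite{Illusie}.
By proposition \ref{symbols} the sheaf $\cK^1_m$ is a quotient of (\ref{BKG}).
Thus an element of
$$
H^0(X_0,W\Om^2_{\log})=\varprojlim H^0(X_0,K_2/p^m)
$$
determines compatible sections of the sheaves $\cK_m^1$.

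\section{The quantum torus of a chart}
From now on $X_0$ has dimension $2n$, and we fix $m\ge1$. A {\it chart} is a
system of toric coordinates $c=(x_1,\dots,x_n,y_1,\dots,y_n)$. We put
$\xi_c=\sum x_i\otimes y_i$. Let us begin with a Darboux theorem.

\begin{teo}\label{darboux}
Let $\xi\in A^\times\otimes A^\times$, and let $\om(\xi)$ be nondegenerate.
Then locally there is a chart $c$ such that $\xi-\xi_c$ is null modulo $p^m$.
\end{teo}
{\bf Proof.} It suffices to work near a closed point of ${\rm Spec}\,A_0$, which
we may assume to be rational. Choose \'etale coordinates $t_j$ vanishing at this
point, and the Frobenius lift with $\vf(t_j)=t_j^p$.

We first solve the problem in $W[[t]]$, where $t_j$ and $dt_j$ are given degree
$1$. Choose linear forms $\lambda_i,\mu_i$ such that
$\sum d\lambda_i\wedge d\mu_i$ is the constant term of $\om(\xi)$, and start
with $x_i=1+\lambda_i$, $y_i=1+\mu_i$. The components of $\beta(\xi-\xi_c)$ of
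degrees $1$ and $2$ are closed, hence exact. Suppose that the components of
degree less than $N$ are exact, where $N\ge3$. Write the component of degree $N$
as $\sum(f_i\,d\mu_i-g_i\,d\lambda_i)$, and replace $x_i$ by $x_i(1+f_i)$ and
$y_i$ by $y_i(1+g_i)$. Since $\vf$ multiplies degrees by $p$, formula
(\ref{reg}) shows that $\beta(\xi_c)$ changes by
$\sum(f_i\,d\mu_i+\lambda_i\,dg_i)$ and by terms of degree greater than $N$.
So the component of degree $N$ becomes exact. In the limit
$\beta(\xi-\xi_c)=dF$. Then $\om(\xi-\xi_c)$ is fixed by $\vf_2$, and therefore
it is zero.

To algebraize this solution put $r=m+1$ and consider the homomorphism
$$
W_r(A_0)\to A/p^r\,,\qquad
(a_0,\dots,a_{r-1})\mapsto\sum p^i\,\tilde a_i^{\,p^{r-i}}\,,
$$
where $\tilde a_i$ lifts $a_i$. It is finite, its image is killed by $d$, and it
intertwines the Witt vector Frobenius with $\vf$. Hence for every $A_0$-algebra
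$S$ the operators $\partial/\partial t_j$ and $\vf$ extend naturally to
$$
E(S)=A/p^r\otimes_{W_r(A_0)}W_r(S)\,.
$$
Recall that $W_r(A_0)$ is Noetherian and that $W_r$ preserves \'etale maps (see
the appendix of \cite{LZ}). If $S$ is \'etale over $A_0$, then $E(S)$ is the
\'etale $A/p^r$-algebra which lifts $S$. If $\mm$ is the ideal of our point,
then the rings $E(A_0/\mm^N)$ are Artinian quotients of $W[[t]]$. Their limit is
$E(\widehat{A}_0)$, because $A/p^r$ is finitely presented over $W_r(A_0)$ and the
rings $W_r(A_0/\mm^N)$ are Artinian.

Now consider over $E(S)$ the equations
$$
\om(\xi-\xi_c)=p^m\rho\,,\qquad\beta(\xi-\xi_c)=dF+p^m\gamma\,.
$$
The unknowns are the units $x_i,y_i$, the function $F$, the forms $\rho,\gamma$,
and the elements $\ell(u)$ for $u=x_i,y_i$, subject to
$\vf(u)\exp(p\,\ell(u))=u^p$. The set of solutions is a functor of $S$ which
commutes with filtered colimits. It is nonempty for $S=\widehat A_0$. Artin's
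approximation theorem (\cite{Artin}, theorem 1.12) says that such a functor is
nonempty on an \'etale neighborhood of the point. We lift the resulting units
from characteristic $p^r$ arbitrarily. They form a chart because $\om(\xi_c)$
is nondegenerate. $\Box$

Let $c$ be a chart, and let the weights (\ref{weights}) refer to $c$. We denote
by $Q_c$ the module $A\otimes_W\La_m$ with the associative product
\begin{equation}\label{star}
f\star g=q^{\langle a,b\rangle/2}fg\,,\qquad f\in A(a)\,,\quad g\in A(b)\,,
\end{equation}
where $\langle a,b\rangle=\sum_i(a_{n+i}b_i-a_ib_{n+i})$ and the exponent is
computed in $\bbZ/p^m$. The construction commutes with \'etale localization, and
we regard $Q_c$ as a sheaf. By (\ref{gr}) we have
\begin{equation}\label{first}
f\star g\equiv fg+\frac h2\{f,g\}\mod h^2\,.
\end{equation}

The following properties are immediate from (\ref{weights}) and (\ref{star}).
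\begin{itemize}
\item The algebra $Q_c$ is obtained from its central subring
$\vf_c^m(A)\otimes\La_m$ by adjoining $p^m$-th roots $x_i,y_i$ of
$\vf_c^m(x_i),\vf_c^m(y_i)$, with $y_ix_i=qx_iy_i$ and all other pairs
commuting. For $r\le m$ the algebra $Q_c/\Phi_r$ has the same presentation with
$\vf_c^r$ and $p^r$.
\item An element $u=\sum u_a$ is central modulo an ideal of $\La_m$ if and only
if $(q^{p^{v(a)}}-1)\,u_a$ vanishes modulo this ideal for all $a$.
\item For $0\le r\le m$ the map $\vf^r_c$ defines a central homomorphism, the
{\it quantum Frobenius map}
\begin{equation}\label{sr}
s_r:A\to Q_c/\Phi_r\,.
\end{equation}
\end{itemize}

\begin{defi}
Let $c$ and $c'$ be two charts. An isomorphism of sheaves of $\La_m$-algebras
$Q_c\to Q_{c'}$ is admissible if it intertwines the maps (\ref{sr}) for
$0\le r\le m$. It is strict if, in addition, it is the identity modulo $h^2$.
\end{defi}
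For $r=0$ admissibility says that the isomorphism is the identity modulo $h$.

To construct admissible isomorphisms we need $q$-difference operators. Let $z$
be any toric coordinates and let $R=A\otimes_W\La_m$ with its commutative
product. We extend $\vf=\vf_z$ to $R$ by $\vf(q)=q^p$, so that $\ell$ is defined
on $R^\times$. Let $\si_j$ be the automorphism of $R$ which acts on weight $a$
by $q^{a_j}$. It commutes with $\vf$ and $\ell$, and
$\si_j\equiv1+h\theta_j$ modulo $h^2$.

\begin{pred}\label{log}
{\rm (i)} The map $\ell:1+h^2R\to h^2R$ is bijective, and the map
$\ell:1+hR\to hR$ is locally surjective.

{\rm (ii)} Let $\si$ be a monomial in the $\si_j^{\pm1}$. Let $u\in R^\times$
reduce to $w\in A^\times$ modulo $h$, and put $N_r=\prod_{0\le t<p^r}\si^t(u)$.
Then
\begin{equation}\label{norm}
N_r\equiv\vf^r(w)\mod\Phi_r\,,\qquad 1\le r\le m\,,
\end{equation}
if and only if $\ell(N_r)\equiv0$ modulo $\Phi_r$ for $1\le r\le m$.
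\end{pred}
{\bf Proof.} A computation in $A[[h]]$ gives
$\ell(1+h^ia)\equiv h^i(a-p^{i-1}\vf(a))$ modulo $h^{i+1}$. On $\cO/p^m$ the
operator $1-p^{i-1}\vf$ is bijective for $i\ge2$. For $i=1$ it is locally
surjective, as one sees by solving $m$ Artin-Schreier equations. Together with
(\ref{gr}) this proves (i).

For (ii) we use induction on $r$. The congruence (\ref{norm}) is trivially true
for $r=0$, and we assume it for $r-1$. Put $\tau=\si^{p^{r-1}}$, so that
$N_r=\prod_{t<p}\tau^t(N_{r-1})$. Modulo $\Phi_{r-1}$ we have $\tau=1$ and
$N_r\equiv\vf^{r-1}(w)^p$. Since $\Phi_r$ divides $\vf(\Phi_{r-1})$, we get
$\vf(N_r)\equiv\vf^r(w)^p$ modulo $\Phi_r$. The ring $R/\Phi_r$ has no
$p$-torsion. Therefore $\ell(N_r)$ vanishes in it if and only if the element
$\epsilon=N_r/\vf^r(w)$ satisfies $\epsilon^p=1$.

It remains to show that $\epsilon^p=1$ implies $\epsilon=1$. Put
$\varpi=q^{p^{r-1}}-1\in R/\Phi_r$. Then $\varpi^{p-1}$ is $p$ times a unit, so
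$\varpi^2$ divides $p$. The operator $\tau-1$ is divisible by $\varpi$, and
$\tau^t\equiv1+t(\tau-1)$ modulo $\varpi^2$. As $p$ divides $\sum_{t<p}t$,
we obtain
$$
N_r\equiv N_{r-1}^p\equiv\vf(N_{r-1})=\vf^r(w)\mod\varpi^2\,.
$$
Thus $\epsilon\equiv1$ modulo $\varpi^2$. The binomial formula now shows that
$\epsilon^p-1$ is $p(\epsilon-1)$ times a unit. $\Box$

The next theorem is the central step of the paper.

\begin{teo}\label{compare}
Two charts $c$ and $c'$ satisfy $\xi_c=\xi_{c'}$ in $\cK_m$ if and only if
locally there is an admissible isomorphism $Q_c\to Q_{c'}$.
\end{teo}
{\bf Proof.} Either condition implies $\om(\xi_c)\equiv\om(\xi_{c'})$ modulo
$p^m$. For the second condition this follows from (\ref{first}).

The substitution $(x_i,y_i)\mapsto(y_i,x_i^{-1})$ changes neither $Q_c$, nor the
maps $s_r$, nor the class of $\xi_c$. Every Lagrangian subspace is transversal
to some coordinate Lagrangian subspace. Hence, after such substitutions and a
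localization, we may assume that
$$
z=(x_1,\dots,x_n,x_1',\dots,x_n')
$$
are toric coordinates. Until the end of the proof $\vf$, $\ell$, $\si_j$, and
the weights refer to $z$. Put
$w=(y_1,\dots,y_n,{y_1'}^{-1},\dots,{y_n'}^{-1})$. Then
$\xi_c-\xi_{c'}=\sum z_j\otimes w_j$, and the congruence of the two forms reads
\begin{equation}\label{closed}
\theta_i\log w_j\equiv\theta_j\log w_i\mod p^m\,.
\end{equation}
Furthermore, $\beta(\xi_c-\xi_{c'})=-\sum\ell(w_j)\dlog z_j$. We represent
weights by vectors with $0\le a_j<p^m$. The equality $\xi_c=\xi_{c'}$ then means
that locally
\begin{equation}\label{exact}
\ell(w_j)=\sum_aa_jF_a+p^mg_j\,,\qquad j=1,\dots,2n\,,
\end{equation}
for some $F,g_j\in A$.

\smallskip
{\it The $q$-difference module.} Assume (\ref{exact}) and set
\begin{equation}\label{bj}
b_j=\sum_a[a_j]\,F_a+[p^m]\,g_j\in R\,.
\end{equation}
By proposition \ref{log} we may assume that there are units $\hat w_j\in R$ with
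$\hat w_j\equiv w_j$ modulo $h$ and $\ell(\hat w_j)=b_j$. Consider the operators
$T_j=\hat w_j\si_j$ on $R$.

These operators commute. Indeed, the group commutator of $T_i$ and $T_j$ is
multiplication by $\hat w_i\si_i(\hat w_j)/(\hat w_j\si_j(\hat w_i))$. This unit
lies in $1+h^2R$ by (\ref{gr}) and (\ref{closed}). It is killed by $\ell$,
because $h[p^m]=0$ and hence
$(\si_i-1)b_j=h\sum_a[a_i][a_j]F_a$ is symmetric in $i$ and $j$. So it equals $1$.

Next, for $1\le r\le m$ we have
$$
\sum_{t<p^r}\si_j^t(b_j)\equiv\sum_a[p^ra_j]\,F_a\equiv0\mod\Phi_r\,.
$$
Proposition \ref{log} therefore gives
\begin{equation}\label{Tpower}
T_j^{p^r}\equiv\vf^r(w_j)\mod\Phi_r\,,\qquad0\le r\le m\,.
\end{equation}

\smallskip
{\it The two actions.} The operator $T_i^{p^m}$ is multiplication by an element
of $R$. This element is fixed by all $\si_j$, since it commutes with all $T_j$.
By (E) there is a unique homomorphism $\lambda:A\to R$ which lifts
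$f\mapsto f^{p^m}$ modulo $(p,h)$ and satisfies $\lambda(x_i)=z_i^{p^m}$,
$\lambda(y_i)=T_i^{p^m}$. By uniqueness its image is fixed by all $\si_j$.
The presentation of $Q_c$ now shows that
$$
x_i\mapsto z_i\,,\qquad y_i\mapsto T_i\,,\qquad\vf_c^m(f)\mapsto\lambda(f)
$$
is a left action of $Q_c$ on $R$. In the same way $x_i'\mapsto z_{n+i}$,
$y_i'\mapsto T_{n+i}^{-1}$ extends to a right action of $Q_{c'}$. The two
actions commute.

We claim that, on either side, $s_r(f)$ acts on $R/\Phi_r$ as multiplication by
$\vf^r(f)$. By (\ref{Tpower}) and the presentation of $Q_c/\Phi_r$, this rule and
the operators $z_i,T_i$ do define a left action. In it $\vf_c^m(f)$ acts by
$\vf^r(\vf_c^{m-r}(f))$, which equals $\lambda(f)$ by (E). So it is the action
constructed above. The same argument applies on the right.

For $r=0$ the claim says that both actions reduce to multiplication modulo $h$.
Since all modules involved are complete and flat over $\La_m$, the module $R$ is
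free on the generator $1$ over each of the two algebras. The formula
$u\cdot1=1\cdot\psi(u)$ defines an isomorphism $\psi:Q_c\to Q_{c'}$, compatible
with localization. By the claim it is admissible.

\smallskip
{\it The converse.} Let $\psi$ be admissible, and regard $M=Q_{c'}$ as a
$Q_c$-$Q_{c'}$-bimodule. Let $Z_j$ be the operators of left multiplication by
$x_i$ and right multiplication by $x_i'$. Let $T_j$ be the operators of left
multiplication by $y_i$ and right multiplication by ${y_i'}^{-1}$.

The $Z_j$ and the center of $Q_{c'}$ generate a commutative algebra $S$ of
operators on $M$, finite over $\vf_{c'}^m(A)$. Its action on $M/(p,h)M=A_0$ gives
a surjection $S\to A_0$. By the Artin-Rees lemma a power of the kernel lies in
$pS$. Hence (E) gives a homomorphism $R\to S$ with $z_j\mapsto Z_j$, and $M$ is
free over $R$ on the generator $1$. Again by (E), conjugation by $T_j$ induces
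$\si_j$ on $R$. So $T_j=\hat w_j\si_j$ for some units $\hat w_j$.

By admissibility $s_r(f)$ acts on $M/\Phi_r$ in the same way from both sides.
It commutes with $S$, so it acts by an element $\mu(f)\in R/\Phi_r$. The
homomorphism $\mu$ lifts $f\mapsto f^{p^r}$ and sends $z_j$ to $z_j^{p^r}$.
Hence $\mu=\vf^r$, and (\ref{Tpower}) holds.

For $e\in\bbZ^{2n}$ write $T^e=\hat w_e\si^e$. Since the $T_j$ commute,
(\ref{Tpower}) and proposition \ref{log} give
$\sum_{t<p^r}\si^{te}\ell(\hat w_e)\equiv0$ modulo $\Phi_r$. Suppose that
$p^\rho$ divides $e\cdot a$, where $\rho\le m$. Taking components of weight $a$
we see that $\ell(\hat w_e)_a$ is divisible by $\Phi_1,\dots,\Phi_\rho$. As $A$
has no $p$-torsion, it is divisible by their product. At $q=1$ we get
$$
\sum_je_j\,\ell(w_j)_a\in p^\rho A(a)\,.
$$
Apply this to a basis of $\bbZ^{2n}$ in which all vectors but one are orthogonal
to $a$. It follows that $\ell(w_j)_a\equiv a_jF_a$ modulo $p^m$ for some
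$F_a\in A(a)$ and all $j$. This is (\ref{exact}). $\Box$

It remains to measure the ambiguity of the comparison. For $i\ge2$ let $\cG^i$
be the sheaf of admissible automorphisms of $Q_c$ which are the identity modulo
$h^i$.

\begin{pred}\label{rigid}
{\rm (i)} Every admissible automorphism of $Q_c$ is locally inner.

{\rm (ii)} If an admissible isomorphism $Q_c\to Q_{c'}$ exists, then locally a
strict one exists.

{\rm (iii)} The coefficient of $h^i$ identifies $\cG^i/\cG^{i+1}$ with the sheaf
of Hamiltonian vector fields modulo $p^m$, and thus with $\cH_m$.
\end{pred}
{\bf Proof.} (i) We use induction on $m$, the case $m=0$ being trivial. Inner
automorphisms are admissible. So we may assume that our automorphism $\psi$ is
the identity modulo $q^{p^{m-1}}-1$. We may also assume that $A_0$ is a domain.

The algebra $D=Q_c/\Phi_m$ is finite and free over its center
$Z\cong A\otimes_WW[q]/\Phi_m$, which is a regular ring, and $\psi$ acts on $D$
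linearly over $Z$. The algebra $D[1/p]$ is a tensor product of symbol algebras,
hence an Azumaya algebra. Consider
$$
L=\{u\in D\ :\ \psi(b)\,u=u\,b\ \mbox{ for all }b\in D\}\,.
$$
This $Z$-module is the kernel of a map of finite free modules, so it is
reflexive. It has rank one by the Skolem-Noether theorem. Since $Z$ is regular,
$L$ is invertible, and locally $L=Zu$. Then $u$ is a unit in $D[1/p]$, and
$u\notin hD$. Write $uu'=h^N$ with $u'\in D$ and $N$ minimal. As $D/h=A_0$ is a
domain, $N=0$. So $u$ is a unit, and $\psi=\Ad(u)$ on $D$.

The image of $u$ in $D/(q^{p^{m-1}}-1)=Q_c\otimes\La_{m-1}/p$ is central. The
annihilator of $q^{p^v}-1$ is generated by $(q^{p^{m-1}}-1)/(q^{p^v}-1)$ both in
$\La_{m-1}$ and in $\La_{m-1}/p$. Hence this image lifts to a central element
$u_1$ of $Q_c\otimes\La_{m-1}$. Since $\La_m$ is the fiber product of
$\La_{m-1}$ and $\La_m/\Phi_m$ over $\La_{m-1}/p$, the pair $(u_1,u)$ is a unit of
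$Q_c$. Conjugation by it is $\psi$.

(ii) The map $*$ which fixes $A$ and sends $q$ to $q^{-1}$ is an anti-involution
of both algebras. It preserves the ideals $(\Phi_r)$ and the maps $s_r$. If
$\psi\equiv1+h\nu$ modulo $h^2$ is admissible, then so is
$*\psi*\equiv1-h\nu$. By (i) there is locally a unit $u$ with
$\Ad(u)\equiv1-2h\nu$. Since $p^m\nu=0$, the isomorphism
$\psi\circ\Ad(u)^{(p^m+1)/2}$ is strict.

(iii) Let $\Ad(u)\in\cG^i$, so that $u$ is central modulo $h^i$. Lift its
components to $A(a)[q]$. With $v=v(a)$ we have
$$
(q^{p^v}-1)\,u_a=h^i\mu_a+(q^{p^m}-1)\,\kappa_a\,,
$$
that is,
$$
[p^v]\Big(u_a-\frac{q^{p^m}-1}{q^{p^v}-1}\,\kappa_a\Big)=h^{i-1}\mu_a\,.
$$
At $q=1$ the factor $[p^v]$ equals $p^v$, which is not a zero divisor. So the
expression in parentheses is divisible by $h^{i-1}$. Thus $u$ is congruent to a
central element modulo $h^{i-1}$. This element is a unit because $i\ge2$.
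Therefore $\cG^i$ consists locally of the automorphisms $\Ad(1+h^{i-1}b)$ with
$b\in Q_c$. Modulo $h^{i+1}$ such an automorphism is $1+h^i\{b,\cdot\}$. $\Box$

\section{The quantization theorem}
We now pass to the global objects whose local models were studied above.

\begin{defi}
A cyclotomic quantization of level $m$ of $X$ is a sheaf $\cQ_m$ of
$\La_m$-algebras together with a $\La_m$-linear isomorphism
$\cQ_m/h^2\cong\cO\otimes\La_m/h^2$ and homomorphisms
$s_r:\cO\to\cQ_m/\Phi_r$, $0\le r\le m$, such that these data are locally
isomorphic to those of some $Q_c$. A cyclotomic quantization of $X$ is a
sequence of such $\cQ_m$, $m\ge1$, with isomorphisms
$\cQ_{m+1}\otimes\La_m\cong\cQ_m$ which respect the data.
\end{defi}

By theorem \ref{compare} the classes $\xi_c$ of the local models of $\cQ_m$ glue
to a section of $\cK_m$. We call it the {\it class} of $\cQ_m$. The class of a
cyclotomic quantization is thus a symplectic $K_2$-structure $\xi$.

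A cyclotomic quantization gives a quantization in the usual sense. Indeed, put
$J=(p,h)$. For $m$ large with respect to $N$ the sheaf $\cQ_m/J^N$ is flat over
$\La/J^N$ and does not depend on $m$. Its $J$-adic graded pieces are direct sums
of copies of $\cO_{X_0}$, so they are acyclic on affine schemes. Hence the
sections of $\cQ=\varprojlim\cQ_m$ over an affine open subset $U$ form a complete
flat $\La$-algebra which reduces to $\cO(U)$ modulo $h$. By (\ref{first}) its
Poisson bracket is that of $\om(\xi)$. In particular, $\cQ/p$ is a quantization
of $X_0$ over $k[[h]]$ in the sense of \cite{BK}.

To glue the local models we impose the condition
\begin{equation}\label{H}
H^1(X_0,B_1)=H^2(X_0,B_1)=0\,.
\end{equation}
By (\ref{Bj}) it implies the same vanishing for all $B_j$ and $\cH_m$. We will
see in section 4 that it is automatic in the cases of main interest.

\begin{teo}\label{main}
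Let $X_0$ be a smooth separated scheme of finite type over a perfect field of
characteristic $p>2$, and assume (\ref{H}).

{\rm (i)} For every lift $X$ of $X_0$, taking the class is a bijection between
the isomorphism classes of cyclotomic quantizations of $X$ and the symplectic
$K_2$-structures on $X$.

{\rm (ii)} Let $\xi_0\in H^0(X_0,W\Om^2_{\log})$ have a nondegenerate image
$\om_0\in H^0(X_0,\Om^2_{X_0})$. Then there is a lift $X$ with a $K_2$-structure
$\xi$ which agrees with $\xi_0$ in all the sheaves $\cK_m^1$. The pair $(X,\xi)$
is unique up to isomorphism.

Consequently $\xi_0$ determines, up to isomorphism, a quantization of
$(X_0,\om_0)$ over $k[[h]]$ together with an extension of it to $W[[h]]$.
\end{teo}
{\bf Proof.} (i) Let $V$ be \'etale over $X$ with $H^1(V,\cH_m)=0$. Consider two
quantizations of level $m$ of $V$ with the same class. By theorem \ref{compare}
and proposition \ref{rigid} they are locally isomorphic. Let $\cI_i$ be the sheaf
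of isomorphisms modulo $h^i$ which locally lift to isomorphisms of cyclotomic
quantizations. Then $\cI_2$ is a point, and $\cI_{i+1}\to\cI_i$ is a torsor over
$\cH_m$ by proposition \ref{rigid}. So a section of $\cI_i$ over $V$ lifts
successively to all the $\cI_j$. The limit of these lifts respects the maps
$s_r$, since $\cQ_m/\Phi_r$ is $h$-adically separated. We conclude that
\begin{equation}\label{lifting}
\mbox{every section of $\cI_i$ over $V$ lifts to an isomorphism over $V$.}
\end{equation}
For $V=X$ this proves uniqueness at level $m$.

Let $\xi$ be a symplectic $K_2$-structure. By theorem \ref{darboux} there is a
finite affine \'etale cover $\{U_\alpha\}$ of $X$ with charts $c_\alpha$ such
that $\xi_{c_\alpha}=\xi_m$. All fiber products of the $U_\alpha$ over $X$ are
affine. Hence the \v{C}ech complex of the cover computes the cohomology of
$\cH_m$, and (\ref{lifting}) provides strict isomorphisms
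$\psi_{\alpha\beta}:Q_{c_\beta}\to Q_{c_\alpha}$ over
$U_\alpha\times_XU_\beta$. Suppose that
$$
\psi_{\alpha\beta}\,\psi_{\beta\gamma}\equiv\psi_{\alpha\gamma}\mod h^i\,,
$$
which is true for $i=2$. All the $\psi_{\alpha\beta}$ are the identity modulo
$h$, so they act trivially on $\cG^i/\cG^{i+1}$. Therefore the defect modulo
$h^{i+1}$ is a \v{C}ech $2$-cocycle with values in $\cH_m$. By (\ref{H}) it is
the coboundary of a $1$-cochain. We lift this cochain to $\cG^i$ by
(\ref{lifting}) and use it to correct the $\psi_{\alpha\beta}$. The congruence
then holds modulo $h^{i+1}$. The corrections converge to a descent datum, which
defines $\cQ_m$. By uniqueness $\cQ_{m+1}\otimes\La_m\cong\cQ_m$, and we obtain a
cyclotomic quantization of class $\xi$.

To see that the whole sequence is unique it suffices to lift every automorphism
of $\cQ_m$ to $\cQ_{m+1}$. The leading term of such an automorphism is a global
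section of $\cH_m$. It lifts to $\cH_{m+1}$, because the kernel of
$\cH_{m+1}\to\cH_m$ is $B_{m+1}$. By (\ref{lifting}) the lifted section is the
leading term of an automorphism of $\cQ_{m+1}$. We divide by this automorphism
and repeat. The resulting infinite product converges to the required lift.

(ii) We construct inductively a smooth lift $X_{(r)}$ over $W/p^r$ with
compatible sections of the sheaves $\cK_m^r$, starting from $X_0$ and $\xi_0$.

We claim that for $m\ge r$ the map $\eta\mapsto\varepsilon(p^{r-1}\eta)$ induces
an exact sequence
\begin{equation}\label{step}
0\to\Om^1_{X_0}/B_{r-1}\to\cK_m^{r+1}\to\cK_m^r\to0\,.
\end{equation}
Only the kernel on the left has to be determined. By (\ref{eps}) we have
$\varepsilon(p\,dF)=0$, so the kernel contains $B_{r-1}$. Conversely, if $\eta$
lies in the kernel, then (\ref{eps}) shows that $p^{r-1}\vf_1\eta$ is locally
exact modulo $p^r$. Thus the reduction of $\vf_1\eta$ lies in $B_r$. Applying $C$
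we see that the reduction of $\eta$ lies in $B_{r-1}$.

Lifts of $X_{(r)}$ to $W/p^{r+1}$ exist locally and are locally isomorphic. The
left term of (\ref{step}) does not depend on $m$. So lifting the sections of all
the $\cK^r_m$ compatibly is the same as lifting the section of $\cK_r^r$, and the
choices form a torsor over $\Om^1_{X_0}/B_{r-1}$. The automorphisms of a lift have
the form $1+p^r\nu$, where $\nu$ is a vector field on $X_0$. Such an automorphism
adds to the class of $u\otimes v$ in $\cK_m^{r+1}$ the element
$$
\varepsilon\big(p^{r-1}\,i_\nu(\dlog u\wedge\dlog v)\big)\,.
$$
Hence it translates the torsor by $i_\nu\om_0$. Since $\om_0$ is nondegenerate,
this action is locally transitive, and its stabilizer is $B_{r-1}$.

Thus the lifts of $X_{(r)}$ together with its sections form a gerbe banded by
$B_{r-1}$. By (\ref{H}) this gerbe has a global object, unique up to isomorphism.
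In the limit over $r$ we obtain $X$ and $\xi$, since $\cK_m^r=\cK_m$ for $r>m$.
The structure $\xi$ is symplectic, so the last assertion follows from (i). $\Box$

\section{Applications}
Let us first remove condition (\ref{H}) from the statement.

\begin{teo}\label{affprop}
Let $X_0$ be a smooth affine or proper variety over a perfect field of
characteristic $p>2$. Every symplectic form on $X_0$ which lifts to
$H^0(X_0,W\Om^2_{\log})$ admits a quantization by a sheaf of $k[[h]]$-algebras.
Once the lift of the form is chosen, there is a canonical such quantization, and
it extends to $W[[h]]$.
\end{teo}
{\bf Proof.} For affine $X_0$ condition (\ref{H}) is clear. Let $X_0$ be proper.
Locally the form $\om_0$ comes from a sum of symbols. We lift them to a local
lift of $X_0$ and apply theorem \ref{darboux}. This gives
$\om_0=\sum_{i=1}^n\dlog x_i\wedge\dlog y_i$. The $n$-th divided power of $\om_0$
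is therefore a volume form $\nu$ with $C(\nu)=\nu$. The map
$f\mapsto C(f\nu)/\nu$ is a left inverse of the Frobenius map of $\cO_{X_0}$.
So Frobenius is injective on $H^i(X_0,\cO_{X_0})$. These spaces are
finite-dimensional and $k$ is perfect, hence it is bijective. It follows that
$H^i(X_0,B_1)=0$ for all $i$, and theorem \ref{main} applies. $\Box$

For the compact varieties singled out in \cite{BK} no condition beyond
$C(\om)=\om$ is needed.

\begin{cor}
Let $k$ be algebraically closed. Let $X_0$ be smooth, proper, and ordinary in the
sense of \cite{BlK}, and let $H^3_{\rm crys}(X_0/W)$ be torsion free. For example,
$X_0$ may be an ordinary abelian variety or an ordinary K3 surface. Then every
symplectic form on $X_0$ with $C(\om)=\om$ admits a quantization which extends to
$W[[h]]$.
\end{cor}
{\bf Proof.} The obstruction to lifting $\om$ to $H^0(X_0,W\Om^2_{\log})$ is a
$p$-torsion element of $H^1(X_0,W\Om^2_{\log})$. For ordinary $X_0$ the tensor
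product of this group with $W$ is $H^1(X_0,W\Om^2)$, which is a direct summand of
$H^3_{\rm crys}(X_0/W)$ (see section 7 of \cite{BlK} and section IV.4 of
\cite{IR}). Hence the obstruction vanishes. $\Box$

The next corollary applies, for instance, to a smooth subvariety of a torus on
which a logarithmic form with integer coefficients is nondegenerate. The number
of symbols may be much larger than the dimension.

\begin{cor}\label{arith}
Let $P$ be a smooth $\bbZ[1/N]$-algebra of relative dimension $2n$. Let $f_i,g_i$
be units of $P$ such that $\om=\sum\dlog f_i\wedge\dlog g_i$ is symplectic. For
every odd prime $p\nmid N$ the $p$-adic completion $\widehat P$ has a quantization
over $\bbZ_p[[q-1]]$ with the following property. Its specialization at a root of
unity $\zeta$ of order $p^r$ has the center $\widehat P[\zeta]$, and becomes an
Azumaya algebra of degree $p^{rn}$ after inverting $p$.
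\end{cor}
{\bf Proof.} Apply theorem \ref{main} (i) to the $K_2$-structure
$\sum f_i\otimes g_i$. The map $s_r$ is defined globally. The assertions about it
are local, and for $Q_c/\Phi_r$ they follow from the presentation given in
section 2. $\Box$

~\\
{\bf Remark.} Canonical lifts of ordinary Calabi-Yau varieties with torsion free
crystalline cohomology were constructed by L. Brantner and L. Taelman \cite{BT}.
The sequence (\ref{step}) is a form of the comparison between $K$-theory classes
on $X$ and on $X_0$ used by S. Bloch, H. Esnault, and M. Kerz \cite{BEK}.

\section{Concluding remarks}
Theorem \ref{main} shows that a $K_2$-structure is exactly the datum needed for a
cyclotomic quantization. We have not proved that a form with $C(\om)=\om$ must
lift to $W\Om^2_{\log}$ in order to have a quantization of some other kind. The
prime $2$ is not covered either. It is excluded in proposition \ref{indep}, in
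the product (\ref{star}), and in proposition \ref{log}, among other places.

In corollary \ref{arith} the primes are treated one at a time. It would be
interesting to know whether these quantizations come from a single algebra over
$\bbZ[1/2N][[q-1]]$, and whether its specializations at all roots of unity can be
glued in the manner of \cite{GSWZ}.

\end{document}
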